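\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\HH{\mathbb{H}}
\def\cH{\mathcal{H}}
\def\PSL{\mathrm{PSL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-Salem Hausdorff Measures]{Non-Salem Hausdorff Measures on Badly
Approximable Numbers and Schottky Limit Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Hausdorff measure on the set of numbers with partial quotients at
most $M$ is not a Salem measure once $M$ is large, and we exhibit Schottky groups
whose Patterson--Sullivan measures are not Salem. Thus square-root cancellation
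fails for the natural measures in the theorems of Jordan--Sahlsten and
Bourgain--Dyatlov. The large Fourier coefficients are detected by the Dedekind eta
function.
\end{abstract}

\maketitle

\section{Main Results}

For a finite Borel measure $\mu$ on $\RR$, put
$\widehat\mu(\xi)=\int e^{-2\pi i x\xi}\,d\mu(x)$ and
\[
\dim_F\mu=\sup\{s\in[0,1] : |\widehat\mu(\xi)|^2|\xi|^{s}\text{ is bounded}\}.
\]
If the support of $\mu$ has Hausdorff dimension $\delta$, then
$\dim_F\mu\le\delta$. We call $\mu$ a Salem measure when equality holds.

For an integer $M\ge2$, define
\[
F_M=\{x\in(0,1)\setminus\QQ : \text{every partial quotient of $x$ is at most $M$}\}.
\]
The union of these sets is the set of badly approximable numbers in $(0,1)$. Let
$\delta_M$ be the Hausdorff dimension of $F_M$, and let $\nu_M$ be
$\delta_M$-dimensional Hausdorff measure on $F_M$, normalized to have mass $1$.

\begin{thm}\label{main-cf}
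For all sufficiently large $M$, the measure $\nu_M$ is not Salem. Moreover, no
probability measure on $F_M$ that is invariant under the Gauss map has Fourier
dimension $\delta_M$.
\end{thm}

For $n\in\ZZ$, put $c_n=n+\frac12$ and
\[
S_n(z)=c_n-\frac{1}{4(z-c_n)}.
\]
This is an element of order $2$ in $\PSL_2(\ZZ)$. For $N\ge3$, let $\Gamma_N$ be
the group generated by $S_0,\dots,S_{N-1}$. Let $d_N$ be the Hausdorff dimension of
its limit set, and let $\mu_N$ be normalized $d_N$-dimensional Hausdorff measure on
that set. The words of even length in $\Gamma_N$ form a Schottky group with the
same limit set (Lemma \ref{group}). Its Patterson--Sullivan measures are smooth
positive multiples of $\mu_N$ \cite{Sul}, so they have the same Fourier dimension
as $\mu_N$.

\begin{thm}\label{main-ps}
For all sufficiently large $N$, the measure $\mu_N$ is not Salem. In particular,
there are Schottky groups in $\PSL_2(\ZZ)$, with limit sets of dimension
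arbitrarily close to $1$, whose Patterson--Sullivan measures are not Salem.
\end{thm}

Both theorems come from quantitative estimates. These say that the Fourier
dimension is asymptotically at least twice as far from $1$ as the Hausdorff
dimension.

\begin{thm}\label{tech-cf}
As $M\to\infty$,
\[
\dim_F\nu_M\le 2\delta_M-1+O(M^{-3/2}).
\]
\end{thm}

\begin{thm}\label{tech-ps}
As $N\to\infty$, we have $1-d_N\approx N^{-1}$ and
\[
\dim_F\mu_N\le 2d_N-1+O(N^{-2}).
\]
\end{thm}

Theorem \ref{main-ps} is immediate from Theorem \ref{tech-ps}. The first assertion
of Theorem \ref{main-cf} follows from Theorem \ref{tech-cf} and Hensley's formula
\cite{Hen}
\begin{equation}\label{hensley}
\delta_M=1-\frac{6}{\pi^2M}+O\Bigl(\frac{\log M}{M^2}\Bigr).
\end{equation}
The second assertion is deduced from the first in Section \ref{sec-limit}.

\medskip
\noindent\textbf{Notation.} We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ for a
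constant $C$, and $A\approx B$ if $A\lesssim B\lesssim A$. Constants do not depend
on $M$ or $N$, except when they come from an assumed bound on a Fourier transform.
Points of the upper half-plane $\HH$ are $z=x+iy$. Hyperbolic area is
$dA=y^{-2}\,dx\,dy$, and $|\nabla f|=y(|f_x|^2+|f_y|^2)^{1/2}$. Complex powers are
principal.

\section{Background and Motivation}

A set in $\RR^n$ is Salem if it supports probability measures with Fourier
dimension arbitrarily close to its Hausdorff dimension. Kahane asked for explicit
examples. Kaufman \cite{K81} showed that the sets of well-approximable numbers are
Salem, and Fraser and Hambrook \cite{FH} used approximation in number fields to
obtain explicit Salem sets of every dimension in $\RR^n$. The measures in these
proofs are built on a very sparse sequence of scales. It is natural to ask whether
the classical nonlinear Cantor sets, with their canonical measures, are examples
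as well.

Kaufman \cite{K80} constructed measures with power Fourier decay on $F_M$ for
$M\ge3$. Queff\'elec and Ramar\'e \cite{QR} improved the exponent and included
$M=2$. Jordan and Sahlsten \cite{JS} proved power decay for a large class of Gibbs
measures for the Gauss map, and their theorem gives $\dim_F\nu_M>0$. Whether the
set of badly approximable numbers is Salem, and whether the sets $F_M$ are, is
recorded as open in \cite{Ham} and \cite{PVZZ} respectively. The obvious candidate
for a Salem measure on $F_M$ is $\nu_M$.

Bourgain and Dyatlov \cite{BD} proved power Fourier decay for the
Patterson--Sullivan measure of every non-elementary Fuchsian Schottky group. When
the limit set has dimension $\delta>1/2$, Lequen and Sahlsten \cite{LS} obtained
the decay exponent
\[
\frac{\delta(2\delta-1)}{(2\delta+1)(3-\delta)}.
\]
Square-root cancellation would give every exponent below $\delta/2$. To our
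knowledge, no upper bound smaller than $\delta/2$ was known for any such group, or
for any $\nu_M$.

There are known obstructions in neighbouring problems. Hambrook and Yu \cite{HY}
showed that badly approximable vectors in $\RR^n$, $n\ge2$, do not form a Salem
set. J.~M.~Fraser \cite{Fra} bounded the Fourier dimension of Patterson--Sullivan
measures of groups with parabolic elements, using the concentration of mass near
parabolic points. Our measures are Ahlfors regular measures on the line, so they
have no such concentration.

Our results concern the measures. We do not decide whether the \emph{sets} $F_M$,
or the set of badly approximable numbers, are Salem. We also give no numerical
thresholds for $M$ and $N$.

\section{Innovations}

The remarks below explain the proofs and the origin of the tools. They are not
used later.

\begin{remark}
We test a measure $\mu$ against $u(x+iy)=y^{1/4}\eta(x+iy)$. This function is
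bounded and transforms simply under the modular group, yet its frequencies are only
the numbers $m^2/24$. As a result, the bound
$|\widehat\mu(\xi)|\lesssim|\xi|^{-\beta}$ with $\beta<1/2$ forces smooth averages
of $u(x+iy)$ against $\mu$ to be $O(y^{\beta-1/4})$. For Lebesgue measure such
averages can have size $y^{1/4}$, which corresponds exactly to $\beta=1/2$.
\end{remark}

\begin{remark}
At scale $y$, the measure $\nu_M$ is roughly obtained from Lebesgue measure by
deleting intervals and multiplying by $y^{\delta_M-1}$. The deleted intervals
correspond to high excursions into the cusp of the modular surface. Since $\eta$ is
a cusp form, deleting them should hardly change the averages of $u$, while the
multiplication enlarges them to $y^{\delta_M-3/4}$. This predicts
$\beta\le\delta_M-1/2$. The groups $\Gamma_N$ are chosen so that they, too, lose
their mass mainly through the cusp.
\end{remark}

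\begin{remark}
For $\nu_M$ we make this precise by following a zero of a Fredholm determinant. The
determinant formula we need is a twisted form of Mayer's \cite{May}. The spectral
theory of powers of $\eta$ was applied to the statistics of closed modular
geodesics by Sarnak \cite{Sar} and Mozzochi \cite{Moz}. The new points are that the
zero moves by only $O(M^{-3/2})$ while the dimension moves by about $M^{-1}$, and
that the zero limits Fourier decay.
\end{remark}

\begin{remark}
For $\mu_N$ we compare two Laplacians. The bottom of the ordinary spectrum is about
$N^{-1}$, whereas the bottom of the weight $1/2$ spectrum is within $O(N^{-2})$ of
its least possible value $3/16$. The reason is that the energy of a function in a
horoball is an $H^{1/2}$ norm of its boundary values, and the weight $|u|^2$ turns
this into an $H^1$ norm. The same feature of cusps underlies the Cauchy laws of
Guivarc'h and Le Jan \cite{GLJ}.
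\end{remark}

\section{Modular Forms: The Eta Function}

The Dedekind eta function has no zeros in $\HH$ and is given by
\begin{equation}\label{eta}
\eta(z)=e^{\pi iz/12}\prod_{n\ge1}(1-e^{2\pi inz})
=\sum_{m\ge1}\Bigl(\frac{12}{m}\Bigr)e^{\pi im^2z/12}.
\end{equation}
For $\gamma\in\mathrm{SL}_2(\ZZ)$ with bottom row $(c,d)$, we have
$\eta(\gamma z)=v(\gamma)(cz+d)^{1/2}\eta(z)$ with $|v(\gamma)|=1$. Put
\[
u(z)=y^{1/4}\eta(z),\qquad Y(z)=\max_{\gamma\in\PSL_2(\ZZ)}\Im\gamma z.
\]
Then $|u|$ is $\PSL_2(\ZZ)$-invariant, and
\begin{equation}\label{u-bounds}
|u|\lesssim Y^{1/4}e^{-\pi Y/12}\lesssim1,\qquad |\nabla u|\lesssim1.
\end{equation}
The gradient bound follows from the first bound and Cauchy's estimate on the disc
of radius $y/2$ about $z$.

\begin{lemma}\label{squares}
Let $0<\beta<1/2$, and let $\mu$ be a finite measure with
$|\widehat\mu(\xi)|\le A(1+|\xi|)^{-\beta}$. Let $h\in C^2(\RR)$ be supported in a
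compact interval $I$. Then, with constants depending on $I$ and $\beta$,
\[
|\widehat{h\mu}(\xi)|\lesssim A\|h\|_{C^2}(1+|\xi|)^{-\beta},
\qquad
\int h(x)u(x+iy)\,d\mu(x)\lesssim A\|h\|_{C^2}\,y^{\beta-1/4}
\]
for all $\xi\in\RR$ and $0<y\le1$.
\end{lemma}

\begin{proof}
The first bound follows from $\widehat{h\mu}=\widehat h*\widehat\mu$ and the
inequalities
\[
|\widehat h(\zeta)|\lesssim\|h\|_{C^2}(1+|\zeta|)^{-2},\qquad
(1+|\xi-\zeta|)^{-\beta}\le(1+|\zeta|)^{\beta}(1+|\xi|)^{-\beta}.
\]
The second then follows from the series in \eqref{eta}, because
$\sum_{m\ge1}m^{-2\beta}e^{-\pi m^2y/12}\lesssim y^{\beta-1/2}$.
\end{proof}

In particular, multiplying a compactly supported measure by a smooth positive
function does not change its Fourier dimension.

For positive integers $a,b$, let
\[
\gamma_{a,b}=\begin{pmatrix}1&0\\a&1\end{pmatrix}\begin{pmatrix}1&b\\0&1\end{pmatrix},
\qquad\text{so that}\qquad
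\gamma_{a,b}(z)=\frac{1}{a+\frac{1}{b+z}}.
\]
The identities $\eta(z+1)=e^{\pi i/12}\eta(z)$ and
$\eta(-1/z)=(z/i)^{1/2}\eta(z)$ give
\[
v(\gamma_{a,b})=e^{\pi i(b-a)/12}.
\]
Moreover, $v$ is multiplicative on products of these matrices, since all the square
roots involved have positive limits on the positive real axis.

\begin{lemma}\label{cocycle}
Let $\gamma=\gamma_{a,b}$, $0\le x\le1$, and $0<y\le1$. Uniformly in $a$ and $b$,
\[
u\bigl(\gamma x+i\gamma'(x)y\bigr)=v(\gamma)u(x+iy)+O(y).
\]
\end{lemma}

\begin{proof}
Put $\epsilon=ay/(ax+ab+1)$, so that $0<\epsilon\le y$. Then
\[
\gamma(x+iy)=\gamma x+\frac{i\gamma'(x)y}{1+i\epsilon},\qquad
u(\gamma(x+iy))=v(\gamma)\Bigl(\frac{1+i\epsilon}{|1+i\epsilon|}\Bigr)^{1/2}u(x+iy).
\]
The point $\gamma(x+iy)$ is within hyperbolic distance $O(\epsilon)$ of
$\gamma x+i\gamma'(x)y$. Now apply \eqref{u-bounds}.
\end{proof}

\section{Modular Forms: The Laplacian of Weight One Half}

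Let $\Gamma$ be a subgroup of $\PSL_2(\ZZ)$. Let $\cH(\Gamma)$ be the Hilbert space
of functions $\Phi=fu$, where $f$ is $\Gamma$-invariant and
$\|\Phi\|^2=\int_{\Gamma\backslash\HH}|\Phi|^2\,dA$ is finite. This is the space of
square-integrable forms of weight $1/2$ and multiplier $v$. Its Laplacian is
\[
\Delta=-y^2(\partial_x^2+\partial_y^2)+\tfrac i2\,y\,\partial_x.
\]
We quote two standard results.

\begin{prop}[\cite{Roe}, \cite{Els}, \cite{Fay}]\label{resolvent}
The operator $\Delta$ is essentially self-adjoint on the smooth elements of
$\cH(\Gamma)$ with compact support modulo $\Gamma$. If $\Re s>1$ and
$\Phi\in\cH(\Gamma)$ is bounded, then
\[
(\Delta-s(1-s))^{-1}\Phi(z)=\int_{\HH}k_s(z,w)\Phi(w)\,dA(w).
\]
Here, with $\varsigma=|z-\bar w|^2/(4\Im z\,\Im w)$,
\[
k_s(z,w)=\Bigl(\frac{w-\bar z}{z-\bar w}\Bigr)^{1/4}
\frac{\Gamma(s+\frac14)\Gamma(s-\frac14)}{4\pi\Gamma(2s)}\,
\varsigma^{-s}\,{}_2F_1\bigl(s+\tfrac14,s-\tfrac14;2s;\varsigma^{-1}\bigr).
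\]
\end{prop}

\begin{prop}[{\cite[Ch.~10]{Hej}, \cite[Ch.~3]{Fis}}]\label{selberg}
For $\Re s>1$, let
\[
Z(s)=\prod_{P}\prod_{j\ge0}\bigl(1-v(P)\,\mathrm N(P)^{-s-j}\bigr).
\]
Here $P$ runs over the primitive conjugacy classes in $\mathrm{SL}_2(\ZZ)$ of trace
greater than $2$, and $\mathrm N(P)$ is the square of the larger eigenvalue. Then
$Z$ extends holomorphically to $\Re s>1/2$. Its order of vanishing at such a point
$s$ is the multiplicity of $s(1-s)$ as an eigenvalue of $\Delta$ on
$\cH(\PSL_2(\ZZ))$.
\end{prop}

\begin{lemma}\label{form}
We have $\Delta\ge3/16$. Let $Q$ be the quadratic form of $\Delta-3/16$. If $g$ is
real, locally Lipschitz and $\Gamma$-invariant, with $gu\in\cH(\Gamma)$, then
\[
Q(gu)=\int_{\Gamma\backslash\HH}|\nabla g|^2|u|^2\,dA
\]
whenever the right side is finite. Also, $Z$ has a simple zero at $s=3/4$.
\end{lemma}

\begin{proof}
Since $\eta$ is holomorphic, a direct calculation gives
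\[
(\Delta-\tfrac3{16})(fu)=-4y^2u\,|u|^{-2}\,\partial_z\bigl(|u|^2\partial_{\bar z}f\bigr).
\]
Integrating by parts, for smooth $f$ with compact support modulo $\Gamma$,
\begin{equation}\label{dbar}
Q(fu)=4\int_{\Gamma\backslash\HH}|\partial_{\bar z}f|^2|u|^2\,dx\,dy\ge0.
\end{equation}
This identity passes to the closure of the form. For real $g$ we have
$4y^2|\partial_{\bar z}g|^2=|\nabla g|^2$. Multiplying $g$ by cutoffs with bounded
gradient shows that $gu$ lies in the form domain, and gives the stated formula.

Now take $\Gamma=\PSL_2(\ZZ)$. By \eqref{dbar}, the eigenfunctions with eigenvalue
$3/16$ are the $fu\in\cH(\Gamma)$ with $f$ holomorphic. Square-integrability
excludes negative powers of $e^{2\pi iz}$ from the expansion of $f$, so $f$ is
constant. The eigenvalue is therefore simple, and Proposition \ref{selberg}
applies.
\end{proof}

\section{Proof of Theorem \ref{tech-cf}: The Operators $K_{s,M}$}

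In this section and the next two, $M=\infty$ is allowed. We set $\delta_\infty=1$
and let $\nu_\infty$ be Lebesgue measure on $[0,1]$.

Let $X$ be the Hardy space $H^2$ of the disc $D=\{|z-1|<3/2\}$. For $\Re s>1/2$,
define operators on $X$ by
\[
L^{\pm}_{s,M}f(z)=\sum_{1\le a\le M}e^{\pm\pi ia/12}(a+z)^{-2s}f\Bigl(\frac1{a+z}\Bigr),
\qquad K_{s,M}=L^+_{s,M}L^-_{s,M}.
\]
For $0\le x\le1$, this gives
\begin{equation}\label{K}
K_{s,M}f(x)=\sum_{\gamma}v(\gamma)\,\gamma'(x)^s f(\gamma x).
\end{equation}
Here and below, $\gamma$ runs over the $\gamma_{a,b}$ with $a,b\le M$.

\begin{lemma}\label{tail}
The map $s\mapsto K_{s,M}$ is holomorphic with values in the trace class. Uniformly
for $s$ in compact subsets of $\{\Re s>1/2\}$, the trace norm satisfies
\[
\|K_{s,M}\|_1\lesssim1,\qquad \|K_{s,M}-K_{s,\infty}\|_1\lesssim M^{-2\Re s}.
\]
\end{lemma}

\begin{proof}
Let $D'=\{|z-1|<5/4\}$. The restriction map $X\to H^2(D')$ is trace class. For
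$z\in D$ and real $a\ge1$, the point $1/(a+z)$ lies in the disc
$\{|\zeta-1|\le1\}$, where $f$ and $f'$ are $O(\|f\|_{H^2(D')})$. So the series
defining $L^\pm_{s,M}$ gives a bounded map $H^2(D')\to X$, holomorphic in $s$ and
with norm $O(1)$.

As a function of the real variable $a$, the expression $(a+z)^{-2s}f(1/(a+z))$
tends to $0$ and has derivative $O(a^{-2\Re s-1}\|f\|_{H^2(D')})$. The partial sums
of $e^{\pm\pi ia/12}$ are bounded. By summation by parts, the terms with $a>M$
define a map $H^2(D')\to X$ of norm $O(M^{-2\Re s})$. Composing with the
restriction map gives both bounds for $L^\pm_{s,M}$, and hence for $K_{s,M}$.
\end{proof}

Put $Z_M(s)=\det(1-K_{s,M})$.

\begin{lemma}\label{det}
We have $Z_\infty=Z$. The kernel of $1-K_{3/4,\infty}$ has dimension one, and
$(1-K_{s,\infty})^{-1}$ has at most a simple pole at $s=3/4$.
\end{lemma}

\begin{proof}
The first assertion is Mayer's calculation \cite{May} with the weights $v$
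inserted. If $P$ maps $\overline D$ into $D$ and has fixed point $x_*\in D$, then
$f\mapsto w\cdot f\circ P$ has trace $w(x_*)/(1-P'(x_*))$. For a product $P$ of
matrices $\gamma_{a,b}$, we have $P'(x_*)=\mathrm N(P)^{-1}$. Hence
\[
\operatorname{tr}K_{s,\infty}^k=\sum_P\frac{v(P)\mathrm N(P)^{-s}}{1-\mathrm N(P)^{-1}},
\]
where $P$ runs over products of $k$ such matrices. Each conjugacy class of trace
greater than $2$ is represented by such a product, uniquely up to cyclic
permutation of the factors. For large $\Re s$, it follows that
\[
\log Z_\infty(s)=-\sum_{k\ge1}\frac1k\operatorname{tr}K_{s,\infty}^k=\log Z(s).
\]
By analytic continuation, $Z_\infty=Z$ on $\Re s>1/2$.

By Lemma \ref{form}, $Z_\infty$ has a simple zero at $3/4$. We use three general
facts about holomorphic trace class families (see \cite{Sim}). The determinant
vanishes exactly when $1-K_s$ has a nonzero kernel. Its order of vanishing is at
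least the dimension of that kernel. Finally, $\det(1-K_s)(1-K_s)^{-1}$ is
holomorphic. These give the remaining assertions.
\end{proof}

\begin{prop}\label{zero}
For all large finite $M$, there are $s_M=3/4+O(M^{-3/2})$ and a unit vector
$\psi_M\in X$ with $K_{s_M,M}\psi_M=\psi_M$.
\end{prop}

\begin{proof}
The Fredholm determinant is Lipschitz on bounded subsets of the trace class. By
Lemma \ref{tail}, $|Z_M(s)-Z_\infty(s)|\lesssim M^{-2\Re s}$ near $3/4$. By Lemmas
\ref{form} and \ref{det}, $|Z_\infty(s)|\gtrsim|s-3/4|$ there. Fix a large constant
$C$. If $M$ is large, then $M^{-2\Re s}\le2M^{-3/2}$ on the circle
$|s-3/4|=CM^{-3/2}$. So Rouch\'e's theorem gives a zero $s_M$ of $Z_M$ inside this
circle.
\end{proof}

\section{Proof of Theorem \ref{tech-cf}: A Functional Equation}

Assume $M$ is so large that $\delta_M\ge9/10$. The change of variables formula for
Hausdorff measure gives
\begin{equation}\label{conformal}
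\int f\,d\nu_M=\int\sum_{1\le a\le M}(a+x)^{-2\delta_M}f\Bigl(\frac1{a+x}\Bigr)d\nu_M(x)
\end{equation}
for bounded Borel $f$. For $f\in X$ and $\Re t<0$, define
\[
G_M(f,t)=\int_0^1\Bigl(\int f(x)u(x+iy)\,d\nu_M(x)\Bigr)y^{-t}\,\frac{dy}{y}.
\]
For $\gamma=\gamma_{a,b}$ and $0\le x\le1$, define
\begin{multline*}
e_\gamma(x,t)=\int_{\gamma'(x)}^1u(\gamma x+iy)\,y^{-t}\,\frac{dy}{y}\\
+\gamma'(x)^{-t}\int_0^1\Bigl(u\bigl(\gamma x+i\gamma'(x)y\bigr)-v(\gamma)u(x+iy)\Bigr)y^{-t}\,\frac{dy}{y}.
\end{multline*}
By Lemma \ref{cocycle}, for $\Re t<1/3$ this is continuous in $(x,t)$, holomorphic
in $t$, and $O(\gamma'(x)^{-1/3})$. Put
\[
R_M(f,t)=\int\sum_\gamma\gamma'(x)^{\delta_M}f(\gamma x)\,e_\gamma(x,t)\,d\nu_M(x).
\]
Since $\gamma_{a,b}'(x)\approx(ab)^{-2}$ and $2(9/10-1/3)>1$, the terms of this
series satisfy
\begin{equation}\label{majorant}
\gamma'(x)^{\delta_M}f(\gamma x)e_\gamma(x,t)\lesssim(ab)^{-17/15}\|f\|_X.
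\end{equation}
So $R_M(\cdot,t)$ is a bounded linear functional on $X$, holomorphic in
$\Re t<1/3$.

\begin{lemma}\label{functional}
For $f\in X$ and $\Re t<0$,
\[
G_M\bigl((1-K_{\delta_M-t,M})f,\,t\bigr)=R_M(f,t).
\]
\end{lemma}

\begin{proof}
Let $g_t(x)=\int_0^1u(x+iy)y^{-t}\,dy/y$, so that $G_M(f,t)=\int fg_t\,d\nu_M$.
Split the integral defining $g_t(\gamma x)$ at $y=\gamma'(x)$, and rescale the
lower part. This gives
\[
g_t(\gamma x)=v(\gamma)\gamma'(x)^{-t}g_t(x)+e_\gamma(x,t).
\]
Applying \eqref{conformal} twice and then \eqref{K}, we obtain
\[
G_M(f,t)=\int\sum_\gamma\gamma'(x)^{\delta_M}f(\gamma x)g_t(\gamma x)\,d\nu_M(x)
=G_M(K_{\delta_M-t,M}f,t)+R_M(f,t).\qedhere
\]
\end{proof}

\begin{lemma}\label{nonvanishing}
If $\psi\ne0$ and $K_{3/4,\infty}\psi=\psi$, then $R_\infty(\psi,1/4)\neq0$.
\end{lemma}

\begin{proof}
Take $f(z)=e^{-\pi iz/12}$. The product in \eqref{eta} shows that
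\[
\int_0^1f(x)\eta(x+iy)\,dx=e^{-\pi y/12}.
\]
Thus $G_\infty(f,t)=\int_0^1e^{-\pi y/12}y^{1/4-t}\,dy/y$. This function continues
meromorphically and has a pole at $t=1/4$. On the other hand, by Lemma
\ref{functional} and meromorphic continuation,
\begin{equation}\label{G-infty}
G_\infty(f,t)=R_\infty\bigl((1-K_{1-t,\infty})^{-1}f,\,t\bigr)\qquad(\Re t<1/3).
\end{equation}
By Lemma \ref{det}, the vector $(1-K_{1-t,\infty})^{-1}f$ has at most a simple pole
at $t=1/4$. Its residue is annihilated by $1-K_{3/4,\infty}$, so it is a multiple
of $\psi$. If $R_\infty(\psi,1/4)$ were zero, then the right side of
\eqref{G-infty} would be holomorphic at $t=1/4$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{tech-cf}: The Limit $M\to\infty$}\label{sec-limit}

Put $t_M=\delta_M-s_M$. By \eqref{hensley} and Proposition \ref{zero}, we have
$t_M\to1/4$, and $\Re t_M<1/4$ for all large $M$.

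\begin{lemma}\label{persist}
For all large $M$, $R_M(\psi_M,t_M)\ne0$.
\end{lemma}

\begin{proof}
We first check that $\nu_M\to\nu_\infty$ weakly. Any limit $\nu$ of a subsequence
satisfies \eqref{conformal} with $M=\infty$ for continuous $f$, because the sums
converge uniformly. Iterate this identity. By Kuzmin's theorem, for $f\in C^1$ the
iterated sums converge uniformly to $((1+x)\log2)^{-1}\int_0^1f$. So $\nu$ is a
multiple of Lebesgue measure, and hence $\nu=\nu_\infty$.

Suppose $R_M(\psi_M,t_M)=0$ for infinitely many $M$. By Lemma \ref{tail},
$K_{s_M,M}$ converges in norm to the compact operator $K_{3/4,\infty}$. So, along a
subsequence of these $M$, the vectors $\psi_M=K_{s_M,M}\psi_M$ converge to a unit
vector $\psi$ with $K_{3/4,\infty}\psi=\psi$. By \eqref{majorant}, the integrand in
$R_M(\psi_M,t_M)$ converges uniformly on $[0,1]$ to the integrand in
$R_\infty(\psi,1/4)$, which is continuous. Therefore $R_\infty(\psi,1/4)=0$,
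contrary to Lemma \ref{nonvanishing}.
\end{proof}

Fix a large $M$, and suppose $\dim_F\nu_M>2\Re t_M+1/2$. Choose $\beta$ with
\[
\Re t_M+\tfrac14<\beta<\tfrac12,\qquad
|\widehat{\nu_M}(\xi)|\lesssim(1+|\xi|)^{-\beta}.
\]
Apply Lemma \ref{squares} with $h$ equal to $f\in X$ times a fixed cutoff that is
$1$ on $[0,1]$. It shows that the integral defining $G_M(\cdot,t)$ converges for
$\Re t<\beta-1/4$, and gives a holomorphic family of bounded functionals on $X$
there. So the identity in Lemma \ref{functional} holds on this half-plane, which
contains $t_M$. With $f=\psi_M$ and $t=t_M$, its left side is zero. This
contradicts Lemma \ref{persist}. We conclude that
\[
\dim_F\nu_M\le2\Re t_M+\tfrac12=2\delta_M-1+O(M^{-3/2}),
\]
which is Theorem \ref{tech-cf}.

It remains to prove the second assertion of Theorem \ref{main-cf}. Let $T$ be the
Gauss map. Suppose $\rho$ is a $T$-invariant probability measure on $F_M$ with
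$\dim_F\rho=\delta_M$. Then $\rho$ has finite $s$-energy for every $s<\delta_M$, so
its lower local dimension is at least $\delta_M$ almost everywhere. The
Shannon--McMillan--Breiman and Birkhoff theorems then show that the entropy of
$\rho$ is at least $\delta_M\int\log|T'|\,d\rho$. The potential
$-\delta_M\log|T'|$ has pressure zero on $F_M$, so $\rho$ is its unique equilibrium
state \cite{Bow}. That state is $\nu_M$ times a positive real analytic function,
namely the leading eigenfunction of the operator in \eqref{conformal}. Hence
$\dim_F\rho=\dim_F\nu_M<\delta_M$, a contradiction.

\section{Proof of Theorem \ref{tech-ps}: Fourier Decay and the Spectrum}

In this section, $\Gamma\subseteq\PSL_2(\ZZ)$ is convex cocompact, and its limit
set $\Lambda$ is a compact subset of $\RR$. Let $d=\dim_H\Lambda$, let $\mu$ be
normalized Hausdorff measure on $\Lambda$, and let
\[
\lambda=\inf_f\frac{\int_{\Gamma\backslash\HH}|\nabla f|^2\,dA}{\int_{\Gamma\backslash\HH}|f|^2\,dA}
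\]
be the bottom of the spectrum of the ordinary Laplacian. We assume $\lambda<1/4$.
By the work of Patterson \cite{Pat} and Sullivan \cite{Sul}, we then have
$1/2<d<1$ and $\lambda=d(1-d)$, and the infimum is attained by the bounded
$\Gamma$-invariant function
\begin{equation}\label{poisson}
\phi(z)=c\int\Bigl(\frac{y}{|z-x'|^2}\Bigr)^{d}d\mu(x').
\end{equation}
We choose $c>0$ so that $\int_{\Gamma\backslash\HH}\phi^2\,dA=1$. Then
$\Phi=\phi u$ is a bounded element of $\cH(\Gamma)$.

\begin{prop}\label{spectrum}
Suppose $|\widehat\mu(\xi)|\lesssim(1+|\xi|)^{-\beta}$, where $0<\beta<1/2$. Put
$s_*=d+\frac14-\beta$ and assume $s_*>1/2$. Then the spectral measure of $\Phi$ for
$\Delta$ gives no mass to $(-\infty,s_*(1-s_*))$.
\end{prop}

\begin{proof}
Constants in this proof may depend on $\Gamma$. Fix a compact set $B\subset\HH$. We
claim that
\[
W_s(z)=\int_\HH k_s(z,w)\Phi(w)\,dA(w)
\]
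extends holomorphically from $\Re s>1$ to $\Re s>s_*$, with locally uniform bounds,
uniformly for $z\in B$. Write $w=x+iy$. Choose $\chi\in C_c^\infty(\RR^2)$ that
equals $1$ near $\Lambda\times\{0\}$ and is supported in $\{|y|<y_0\}$, where
$y_0<1$ and $2y_0<\min_B\Im z$. Split the integral using $1=\chi+(1-\chi)$.

On the support of $1-\chi$, \eqref{poisson} gives
$|\Phi(w)|\lesssim(y/(1+|w|^2))^{d}$. The kernel has a logarithmic singularity at
$w=z$ and is $O((y/(1+|w|^2))^{\Re s})$ away from it. So this part is holomorphic
for $\Re s>1/2$, since then $\Re s+d>1$.

On the support of $\chi$, the formula for the kernel gives
$\chi(w)k_s(z,w)=y^sh_{s,z,y}(x)$. Here $h_{s,z,y}$ is holomorphic in $s$ and
supported in a fixed interval. Its $C^2$ norm is bounded uniformly in $z$ and $y$,
and locally uniformly in $s$. So this part equals
\begin{equation}\label{near}
\int_0^{y_0}y^{s-2}\int h_{s,z,y}(x)\,u(x+iy)\,\phi(x+iy)\,dx\,dy.
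\end{equation}
By \eqref{poisson}, $\phi(\cdot+iy)=c\,y^{1-d}p_y*\mu$, where
$p_y(x)=y^{-1}(1+x^2/y^2)^{-d}$. The $L^1$ norm of $p_y$ is finite and independent
of $y$. Hence the measure $\phi(x+iy)\,dx$ has Fourier transform
$O(y^{1-d}(1+|\xi|)^{-\beta})$. By Lemma \ref{squares}, the inner integral in
\eqref{near} is $O(y^{3/4-d+\beta})=O(y^{1-s_*})$. So \eqref{near} is holomorphic
for $\Re s>s_*$, and the claim follows.

Let $\Psi\in\cH(\Gamma)$ have compact support modulo $\Gamma$. By the claim and
Proposition \ref{resolvent}, $\langle(\Delta-s(1-s))^{-1}\Phi,\Psi\rangle$ extends
holomorphically to $\Re s>s_*$. The map $s\mapsto s(1-s)$ is injective on this
half-plane, and its image is an open set containing $I=(-\infty,s_*(1-s_*))$. By
Stone's formula, the spectral projection of $\Phi$ to $I$ is orthogonal to $\Psi$.
Such $\Psi$ are dense, so the projection is zero.
\end{proof}

\section{Proof of Theorem \ref{tech-ps}: The Groups $\Gamma_N$}

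For $n\in\ZZ$, let $T_n$ be the ideal triangle with vertices $n,n+1,\infty$. Let
$H$ be the union of the two hyperbolic half-planes $\{x\le0\}$ and $\{x\ge N\}$.
Put
\[
\Omega=T_0\cup\dots\cup T_{N-1}\cup H.
\]
Note that $\Omega$ contains every $T_n$ and the whole horoball $\{y\ge1\}$.

\begin{lemma}\label{group}
The set $\Omega$ is a fundamental domain for $\Gamma_N$. The group $\Gamma_N$ is
convex cocompact, its limit set lies in $[0,N]$, and its words of even length form
a Schottky group of index $2$.
\end{lemma}

\begin{proof}
The map $S_n$ exchanges the inside and outside of the semicircle over $[n,n+1]$,
and it increases the height of points inside. So a point of maximal height in any
orbit lies in $\Omega$. The half-discs over the intervals $[n,n+1]$ have disjoint
interiors. By the ping-pong argument, $\Gamma_N$ is the free product of the groups
$\langle S_n\rangle$, $0\le n<N$, the set $\Omega$ is a fundamental domain, and the
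limit set lies in $[0,N]$.

Let $\tau(z)=z+1$. The group $\Gamma_0(2)/\{\pm1\}$ is the free product
$\langle\tau\rangle*\langle S_0\rangle$. Each of its parabolic elements is
conjugate to a nonzero power of $\tau$ or of $\tau^{-1}S_0$. So no parabolic
element lies in the kernel of the homomorphism to $\ZZ$ given by $\tau\mapsto1$,
$S_0\mapsto0$. This kernel contains $\Gamma_N$, since $S_n=\tau^nS_0\tau^{-n}$.
Being finitely generated and without parabolic elements, $\Gamma_N$ is convex
cocompact. The words of even length form a torsion-free convex cocompact subgroup
of infinite covolume, which is a Schottky group by \cite[Theorem 15.3]{Bor}.
\end{proof}

We now turn sequences into $\Gamma_N$-invariant functions. For $z\in T_0$, let
$r(z)$ be the hyperbolic distance to the side $\{x=1\}$, and let $r'(z)$ be the
distance to the union of the other two sides. Put $\omega=r'/(r+r')$. Inspection of
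the three cusps gives $r+r'\gtrsim1/Y$, so $|\nabla\omega|\le1/(r+r')\lesssim Y$.

For a real sequence $b=(b_n)_{n\in\ZZ}$ supported in $\{1,\dots,N-1\}$, define
\[
g_b(z)=b_n+(b_{n+1}-b_n)\,\omega(z-n)\qquad(z\in T_n,\ 0\le n<N),
\]
and $g_b=0$ on $H$. The definitions agree on the vertical sides, and $g_b$ is
constant on the bottom side of each $T_n$. So $g_b$ extends to a locally Lipschitz
$\Gamma_N$-invariant function. On $T_n$ it satisfies
\begin{equation}\label{gb}
|g_b-b_n|\le|b_{n+1}-b_n|,\qquad|\nabla g_b|\lesssim|b_{n+1}-b_n|\,Y.
\end{equation}

From here on, $\lambda$, $\phi$ and $\Phi$ are the objects of the previous section
for $\Gamma=\Gamma_N$.

\begin{lemma}\label{small}
We have $\lambda\lesssim1/N$.
\end{lemma}

\begin{proof}
Take $b_n=\sin(\pi n/N)$ for $0\le n\le N$. Let $h=\min(1,\max(0,2-Y/N))$ and
$f=hg_b$. Since $|\nabla Y|=Y$ almost everywhere, we have $|\nabla h|\le2$. In each
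$T_n$, the gradient of $h$ is supported on a set of area $O(1/N)$, and
$\int_{T_n}h^2Y^2\,dA\lesssim N$. By \eqref{gb},
\[
\int_\Omega|\nabla f|^2\,dA\lesssim N\Bigl(\frac1N+\frac1{N^2}\cdot N\Bigr)\lesssim1,
\qquad\int_\Omega f^2\,dA\gtrsim N.\qedhere
\]
\end{proof}

Thus $\lambda<1/4$ for large $N$, and the previous section applies. For $n\in\ZZ$,
let $a_n$ be the mean of $\phi$ over $T_n$. We write $\|\cdot\|_2$ for the norm of
$\ell^2(\ZZ)$, and $a_{\cdot+j}$ for the shifted sequence.

\begin{lemma}\label{means}
For all large $N$ and all integers $j\ge1$, the following hold.
\begin{enumerate}
\item[(a)] $\sum_{n\in\ZZ}\int_{T_n}|\phi-a_n|^2\,dA\lesssim\lambda$.
\item[(b)] $\sum_{n<0}a_n^2+\sum_{n\ge N}a_n^2\lesssim\lambda$, and
$\|a\|_2\approx1$.
\item[(c)] $\|a_{\cdot+j}-a\|_2^2\lesssim j\lambda$.
\item[(d)] $\sum_{n<j}a_n^2\lesssim j\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
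Recall that $\int_\Omega\phi^2\,dA=1$ and $\int_\Omega|\nabla\phi|^2\,dA=\lambda$.

(a) The double of an ideal triangle is a connected hyperbolic surface of finite
area. The eigenvalue $0$ of its Laplacian is simple and isolated. So the Poincar\'e
inequality holds on an ideal triangle, and we sum it over the $T_n$.

(b) The set $H$ is a union of complete vertical lines. Hardy's inequality on each
line gives
\[
\int_H\phi^2\,\frac{dx\,dy}{y^2}\le4\int_H\phi_y^2\,dx\,dy\le4\lambda.
\]
This implies the first bound. Together with (a), it gives
$\pi\sum_{0\le n<N}a_n^2=1-O(\lambda)$.

(c) Since $\{y\ge1\}\subseteq\Omega$, we have
$\int_{y\ge1}(\phi_x^2+\phi_y^2)\,dx\,dy\le\lambda$. Choose a height
$\ell\in[2,2+j]$ with $\int_\RR\phi_x(x+i\ell)^2\,dx\le\lambda/j$. For
$1\le y\le2$, the Cauchy--Schwarz inequality gives
\begin{align*}
\int_\RR|\phi(x+i\ell)-\phi(x+iy)|^2\,dx&\le(j+1)\lambda,\\
\int_\RR|\phi(x+j+i\ell)-\phi(x+i\ell)|^2\,dx&\le j^2\cdot\lambda/j.
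\end{align*}
Going up, across and down, we obtain
\[
\int_1^2\int_\RR|\phi(x+j+iy)-\phi(x+iy)|^2\,dx\,dy\lesssim j\lambda.
\]
The square $[n,n+1]\times[1,2]$ lies in $T_n$. By (a), we may replace $\phi$ by
$a_n$ on each such square at a total cost of $O(\lambda)$. This gives (c).

(d) We have $\sum_{n<j}a_n^2\le2\|a_{\cdot+j}-a\|_2^2+2\sum_{n<0}a_n^2$. Now use
(b) and (c).
\end{proof}

Parts (b) and (d) with $j=N$ give $\lambda\gtrsim1/N$. Since $\lambda=d_N(1-d_N)$
and $d_N>1/2$, Lemma \ref{small} now yields
\begin{equation}\label{codim}
1-d_N\approx\lambda\approx1/N.
\end{equation}

\section{Proof of Theorem \ref{tech-ps}: The Test Function}

\begin{lemma}\label{test}
For all large $N$, there is $\Psi\in\cH(\Gamma_N)$ with
\[
Q(\Psi)\lesssim\lambda^2,\qquad|\langle\Phi,\Psi\rangle|\gtrsim1.
\]
\end{lemma}

\begin{proof}
Let $k=\lfloor\kappa/\lambda\rfloor$, where $\kappa>0$ is a small absolute constant
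to be chosen. Let $a'_n=a_n$ for $k\le n<N$, and $a'_n=0$ otherwise. By parts (b)
and (d) of Lemma \ref{means}, $\|a'-a\|_2^2\lesssim k\lambda$. Define
\[
b_n=\frac1k\sum_{j=0}^{k-1}a'_{n+j}.
\]
This sequence is supported in $\{1,\dots,N-1\}$. By Lemma \ref{means}(c),
\[
\|b-a\|_2\le\|a'-a\|_2+\frac1k\sum_{j=0}^{k-1}\|a_{\cdot+j}-a\|_2
\lesssim(k\lambda)^{1/2}\le\kappa^{1/2}.
\]
Fix $\kappa$ so small that $\|b-a\|_2\le\frac12\|a\|_2$. Then $\|b\|_2\lesssim1$
and $\sum_na_nb_n\ge\frac12\|a\|_2^2\gtrsim1$. Since
$b_{n+1}-b_n=(a'_{n+k}-a'_n)/k$, we also have
\begin{equation}\label{smooth-b}
\|b_{\cdot+1}-b\|_2^2=k^{-2}\|a'_{\cdot+k}-a'\|_2^2\lesssim\lambda/k\lesssim\lambda^2.
\end{equation}

Put $\Psi=g_bu$. By \eqref{u-bounds}, the integral $\int_{T_n}Y^2|u|^2\,dA$ is
finite, and it does not depend on $n$. This is the step that uses the vanishing of
$\eta$ at the cusp. By Lemma \ref{form}, \eqref{gb} and \eqref{smooth-b},
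\[
Q(\Psi)\lesssim\sum_n|b_{n+1}-b_n|^2\int_{T_n}Y^2|u|^2\,dA\lesssim\lambda^2.
\]
Finally, Lemma \ref{means}(a), \eqref{gb}, \eqref{smooth-b} and the
Cauchy--Schwarz inequality give
\[
\langle\Phi,\Psi\rangle=\sum_{n=0}^{N-1}\int_{T_n}\phi\,g_b\,|u|^2\,dA
=\Bigl(\int_{T_0}|u|^2\,dA\Bigr)\sum_na_nb_n+O(\lambda^{1/2}).
\]
The right side is bounded below by a positive constant for large $N$.
\end{proof}

For $A\ge1$, let $\Pi$ be the spectral projection of $\Delta$ to
$(3/16+A\lambda^2,\infty)$. Since $\Delta\ge3/16$,
\[
\|\Pi\Psi\|^2\le\frac{Q(\Psi)}{A\lambda^2}\lesssim\frac1A.
\]
Also $\|\Phi\|\le\sup|u|$. If $\Pi\Phi=\Phi$, then
$1\lesssim|\langle\Phi,\Pi\Psi\rangle|\lesssim A^{-1/2}$. So there is an absolute
constant $A$ such that, for all large $N$, the spectral measure of $\Phi$ gives
positive mass to $[3/16,\,3/16+A\lambda^2]$.

Suppose $|\widehat{\mu_N}(\xi)|\lesssim(1+|\xi|)^{-\beta}$ with $0<\beta<1/2$. For
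large $N$, the number $s_*=d_N+\frac14-\beta$ exceeds $1/2$. By Proposition
\ref{spectrum},
\[
s_*(1-s_*)\le\tfrac3{16}+A\lambda^2,
\qquad\text{that is,}\qquad
\bigl(s_*-\tfrac12\bigr)^2\ge\tfrac1{16}-A\lambda^2.
\]
Hence $s_*\ge3/4-4A\lambda^2$, which means $\beta\le d_N-1/2+4A\lambda^2$. Taking
the supremum over $\beta$ gives
\[
\dim_F\mu_N\le2d_N-1+8A\lambda^2.
\]
Together with \eqref{codim}, this proves Theorem \ref{tech-ps}.

\end{document}
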